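\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ex}{{\textstyle\bigwedge}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\title{Closed geodesics and the cohomology of the universal covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Riemannian or Finsler metric on a compact manifold has infinitely many geometrically distinct closed geodesics unless the universal covering is contractible or has the integral cohomology ring of a compact symmetric space of rank one. No assumption on the fundamental group is made. In the second exceptional case the fundamental group must have finitely many conjugacy classes. As applications we treat all non-trivial connected sums and all non-aspherical $4$-manifolds with infinite fundamental group.
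\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact connected manifold without boundary of dimension $n\ge 2$, with fundamental group $\Gamma$ and universal covering $X$. We ask what can be said about $X$ if some Riemannian or Finsler metric on $M$ has only finitely many geometrically distinct closed geodesics.

For finite $\Gamma$ the answer is known. By the theorems of Gromoll and Meyer~\cite{GM} and of Vigu\'e-Poirrier and Sullivan~\cite{VS} the rational cohomology of $X$ is generated by one element. Building on work of Jones and McCleary~\cite{JM}, Duan and Xie~\cite{DX} recently showed that $X$ has the integral cohomology ring of a compact symmetric space of rank one. Katok's Finsler metrics show that all these rings occur. For Riemannian metrics and finite $\Gamma$ there are always infinitely many closed geodesics, cf.~\cite{OAI,CDZ,W}.

For infinite $\Gamma$ the known results depend on additional hypotheses. Bangert and Hingston~\cite{BH} treated $\Gamma=\Z$ and Taimanov~\cite{T} solvable groups; for residually finite groups see the discussion in~\cite[1.1]{DX}. Shelukhin and Zhang~\cite{SZ} impose conditions on the action of $\Gamma$ on higher homotopy groups. Contreras and Mazzucchelli~\cite{CM} consider generic metrics on manifolds with positive first Betti number. Rademacher and Taimanov~\cite{RT} settled $3$-manifolds and most connected sums. They left open the sums $M_1\#M_2$ with $M_2$ simply-connected, $\pi_1(M_1)$ infinite and $b_1(M_1)=0$.

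Our main result holds for every fundamental group.

\begin{theorem}\label{thm:main}
Let $M$ carry a Riemannian or Finsler metric with only finitely many geometrically distinct closed geodesics. Then one of the following holds:
\begin{itemize}
\item[(a)] $M$ is aspherical.
\item[(b)] The universal covering $X$ has the integral cohomology ring of a simply-connected compact symmetric space $P$ of rank one, and $\Gamma$ has only finitely many conjugacy classes. If $\Gamma$ is infinite, then $\dim P\le n-3$.
\end{itemize}
\end{theorem}

Most of the proof, given in Sections~\ref{sec:morse}--\ref{sec:hopf}, concerns contractible closed geodesics.

\begin{theorem}\label{thm:contr}
Let $M$ carry a Riemannian or Finsler metric with only finitely many geometrically distinct contractible closed geodesics.
\begin{itemize}
\item[(a)] $H_*(X;k)$ is finite-dimensional for every field $k$.
\item[(b)] If $\Gamma$ has only finitely many subgroups of finite index, then $H_*(X;\Z)$ is finitely generated.
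\item[(c)] If $H_*(X;\Z)$ is finitely generated, then $X$ is contractible or has the integral cohomology ring of a simply-connected compact symmetric space of rank one.
\end{itemize}
\end{theorem}

In Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main} and the following application. Its part (a) contains the case left open in~\cite{RT}.

\begin{theorem}\label{thm:appl}
Every Riemannian or Finsler metric on $M$ has infinitely many geometrically distinct closed geodesics in each of the following cases:
\begin{itemize}
\item[(a)] $n\ge3$, $\Gamma$ is infinite, and $M=M_1\#M_2$ where neither summand is a homotopy sphere;
\item[(b)] $n=4$, $\Gamma$ is infinite, and $M$ is not aspherical;
\item[(c)] $H_*(X;\Z)$ contains a non-zero torsion element.
\end{itemize}
For Riemannian metrics the assumption that $\Gamma$ is infinite can be omitted.
\end{theorem}

We do not settle the closed geodesic problem completely. For infinite $\Gamma$ both alternatives of Theorem~\ref{thm:main} remain open, see Section~\ref{sec:remark}.

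When $\Gamma$ is infinite, Morse theory controls only the quotient $\Lambda X/\Gamma$ of the free loop space of $X$, and $X$ need not have finitely generated homology. Section~\ref{sec:finite} deals with this difficulty. Its method is modelled on Kropholler's use of complete cohomology for groups of type $FP_\infty$, cf.~\cite{Kr}. Section~\ref{sec:hopf} follows the plan of Duan and Xie~\cite{DX}: one counts squarefree products, and then uses the finite depth of the loop space homology. We carry this out for a bundle of loop spaces over $M$. In place of their double suspension we use Lemma~\ref{lem:kill}, which makes a separate treatment of torsion in $\pi_2$ unnecessary.

\section{Morse theory on the space of contractible loops}\label{sec:morse}

Let $\Lambda M$ be the Hilbert manifold of closed $H^1$-curves with the energy $E(\gamma)=\int_0^1F(\dot\gamma)^2\,dt$, and let $Y\subset\Lambda M$ be the component of contractible curves. Then $\Lambda X\to Y$ is a covering with group $\Gamma$. The evaluation $\pi:Y\to M$, $\pi(\gamma)=\gamma(0)$, is a fibre bundle. Its fibre is the based loop space $G=\Omega X$.

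We use the following results of Bott and Gromoll--Meyer~\cite{GM}; for Finsler metrics see~\cite{Ra,BL,Lu}. Let $c$ be a closed geodesic with mean index $\alpha$ such that all orbits $S^1\cdot c^m$ are isolated.
\begin{itemize}
\item[(i)] The sequence $\ind(c^m)-m\alpha$ is bounded. If $\alpha=0$, then $\ind(c^m)=0$ for all $m$.
\item[(ii)] The integral local homology of $E$ at $c^m$ on a slice transversal to the orbit is finitely generated. After a shift by $\ind(c^m)$ it lies in degrees $0,\dots,2n-2$, and only finitely many such groups occur as $m$ varies.
\item[(iii)] If $c$ and $c^m$ have the same index and nullity, then iteration induces an isomorphism between the local homology groups of their orbits. If $\alpha=0$, this applies to all large primes $m$.
\end{itemize}

\begin{proposition}\label{pro:morse}
Suppose that there are only finitely many geometrically distinct contractible closed geodesics. Then there is a constant $B$ such that the chain complex of the universal covering of $Y$ is homotopy equivalent to a complex of free $\Z[\pi_1Y]$-modules of rank at most $B$ in every degree.
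\end{proposition}

\begin{proof}
We first show that the orbit in $\Lambda X$ of a closed geodesic of mean index zero has trivial local homology. This is the argument of Bangert and Klingenberg~\cite{BK}. Assume the contrary. By (i) and (ii) we can choose a field $k$ and a maximal degree $j$ in which the local homology over $k$ of such a closed geodesic $c$ is non-zero. Represent a non-zero class by a chain $z$ in a tubular neighbourhood of $S^1\cdot c$, with $E\le E(c)-\varepsilon$ on $\partial z$.

Since $X$ is simply-connected, this neighbourhood can be deformed in $\Lambda X$ into the point curves. Hence the loops $\gamma$ in the support of $z$ have null-homotopies with fixed base point which depend continuously on $\gamma$ and have energy at most some constant $C$. Contract the $m$ copies of $\gamma$ in $\gamma^m$ one after the other. During this homotopy the energy is at most $m^2E(\gamma)+mC$. For large $m$ the iterated chain $z^m$ is therefore zero in $H_j(\Lambda X,\{E<E(c^m)\};k)$.

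On the other hand, for large $m$ no closed geodesic of energy greater than $E(c^m)$ has local homology in degree $j+1$. For positive mean index this follows from (i), and for mean index zero from the choice of $j$. So the local homology of $S^1\cdot c^m$ in degree $j$ injects into the group above. This contradicts (iii).

Now filter $Y$ by sublevel sets, starting with the point curves $M$. The orbit of a closed geodesic in $\Lambda X$ is null-homotopic, so a neighbourhood of it lifts homeomorphically to the universal covering of $Y$. By the first step, closed geodesics of mean index zero thus contribute acyclic complexes. For any other closed geodesic $c^m$ the local pair fibres over the orbit, and the slice is contractible. By (ii) its contribution is equivalent to a free complex of uniformly bounded rank in degrees between $\ind(c^m)$ and $\ind(c^m)+2n$. By (i) each degree meets a bounded number of these intervals. The required complex is obtained by forming successive mapping cones.
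\end{proof}

The hypothesis of Proposition~\ref{pro:morse} passes to finite coverings of $M$. We assume it until the end of Section~\ref{sec:hopf}, and use it only through the following consequences.
\begin{itemize}
\item[(F1)] $H^*(Y;-)$ commutes with direct sums and filtered colimits of local systems.
\item[(F2)] $C_*(\Lambda X;\Z)$ is equivalent to a complex of finitely generated free $\Z\Gamma$-modules.
\item[(F3)] Let $\mathcal L$ be a bounded complex of sheaves of $k$-vector spaces on $Y$ whose cohomology sheaves are locally constant of total rank $\rho$. Then $\dim H^j(Y;\mathcal L)\le B\rho$ for all $j$.
\end{itemize}
The last statement reduces to the case of a local system by the hypercohomology spectral sequence.

\section{Finiteness of the homology of the universal covering}\label{sec:finite}

Let $k$ be a prime field. We regard $k\Gamma$-modules as local systems on $Y$; tensor products are taken over $k$ and carry the diagonal action. Let $C$ be the cellular chain complex of $X$ over $k$. It consists of finitely generated free $k\Gamma$-modules in degrees $0,\dots,n$. The evaluation $\Lambda X\to X$ defines a class
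\begin{equation}\label{eq:eps}
\epsilon\in H^0(Y;C)
\end{equation}
which the augmentation $C\to k$ maps to $1$. Hence $H^*(Y;N)$ is a natural direct summand of $H^*(Y;N\otimes C)$. This allows us to pass from vanishing statements for free coefficients to vanishing statements for trivial coefficients.

\begin{proof}[Proof of Theorem~\ref{thm:contr}\,{\rm(a)}]
It suffices to consider prime fields. Assume that $r$ is the least degree for which $W=H_r(X;k)$ is infinite-dimensional, and put $e=r-1\ge1$. By the Serre spectral sequence the suspension $H_e(G;k)\to W$ has finite-dimensional cokernel.

Let $I=\Hom_k(k\Gamma,W)$. Under Shapiro's isomorphism $H^r(M;I)\cong H^r(X;W)$ the identity of $W$ corresponds to a class $w$. Its pullback to $X$ is an injective map $W\to I$. Pull $w$ back by the $\Gamma$-equivariant evaluation $S^1\times\Lambda X\to X$ and integrate over $S^1$. This gives
\[
\theta\in H^e(Y;I).
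\]
The restriction of $\theta$ to $G$ is the composition $H_e(G;k)\to W\to I$. It is primitive, and its image $W'\subset I$ has countably infinite dimension.

\smallskip
\emph{Case 1: $k=\F_p$, or $e$ is odd.}
The group $H^*(Y;k\Gamma)$ is a module over $H^*(Y;k^\Gamma)=H^*(\Lambda X;k)$. For any $k\Gamma$-module $N$, the usual isomorphism of $N\otimes k\Gamma$ with a free module and (F1) give
\[
H^*(Y;N\otimes k\Gamma)\cong N\otimes H^*(Y;k\Gamma).
\]
Let $(v_i)$ be a basis of $I$ and let $\theta_i\in H^e(\Lambda X;k)$ be the components of the pullback of $\theta$. Under this isomorphism the product of $\theta$ with $\phi\in H^*(Y;k\Gamma)$ is $\sum_i v_i\otimes\theta_i\phi$. In particular $\theta_i\phi=0$ for all but finitely many $i$.

Each $\theta_i$ is nilpotent. If $e$ is odd and $k\ne\F_2$, its square vanishes. Otherwise $\theta_i^{p^a}$ is obtained from $\theta_i$ by Steenrod operations, which commute with integration over $S^1$. So it comes from $H^{p^ae+1}(X;k)$, and this group is zero for large $a$.

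The $\theta_i$ commute up to sign. It follows that every $\phi$ is annihilated by $\theta^{\otimes j}$ for large $j$. Thus the cohomological functor
\[
\widehat H(N)=\varinjlim_j H^{*+je}(Y;N\otimes I^{\otimes j})
\]
vanishes for $N=k\Gamma$, and hence for the finite free complex $N=C$. Applying this to the class~\eqref{eq:eps} we obtain $\theta^{\otimes j}=0$ for some $j$.

Choose $z_1,\dots,z_j\in H_e(G;k)$ with linearly independent images $u_1,\dots,u_j$ in $I$. Since $\theta|_G$ is primitive, the value of $\theta^{\otimes j}$ on the Pontryagin product $z_1\cdots z_j$ is $\sum_{\sigma\in S_j}\pm u_{\sigma(1)}\otimes\dots\otimes u_{\sigma(j)}\ne0$. This is a contradiction.

\smallskip
\emph{Case 2: $k=\Q$ and $e$ is even.}
Let $A^*(Y;-)$ denote Sullivan's polynomial forms with local coefficients, and represent $\theta$ by a closed form. Let $N=\bigoplus_{i\in\Z}N_i$ be a module over $\ex I\rtimes\Gamma$, graded by weights so that $I$ raises the weight by one. Give $N_i$ the cohomological degree $-i(e-1)$. Multiplication by $\theta$ then has degree one and square zero. For $a\le b$ put
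\[
H_{a,b}(N)=H\Big(\bigoplus_{i=a}^bA^*(Y;N_i),\;d+\theta\Big).
\]
The same definition applies to bounded complexes of such modules. Discarding the weight $b$ and including the weight $a-1$ defines a natural map $\tau:H_{a,b}(N)\to H_{a-1,b-1}(N)$. By (F1) the functors $H_{a,b}$ commute with direct sums and filtered colimits.

For a graded $\ex I$-module $F$ let $\Ind F$ be the induced $\ex I\rtimes\Gamma$-module. We claim that
\begin{equation}\label{eq:ghost}
\tau^{2(n+1)}=0\quad\text{on all } H_{a,b}(\Ind F)
\end{equation}
if $F$ is free of rank one. In this case $N=\Ind F$ is free over $\ex I$, with all generators of the same weight.

Consider first the corresponding complex on the fibre $G$, filtered by weight. The first page of its spectral sequence is $\Hom(H_*(G;\Q),N_i)$, $a\le i\le b$, with differential $\theta$. By the Milnor--Moore theorem~\cite{MM} and the primitivity of $\theta|_G$, there is an isomorphism of coalgebras $H_*(G;\Q)\cong\Sym W'\otimes T$ under which $\theta$ is the projection to $W'$. Without the restriction on $i$, the first page is therefore a product of copies of the Koszul complex $\Hom(\Sym W',N)$, which computes $\Ext_{\bigwedge W'}(\Q,N)$.

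This complex is acyclic. Indeed, write $W'$ as an increasing union of finite-dimensional subspaces $W_j$. The complex is the inverse limit, with surjective transition maps, of the Koszul complexes of the $W_j$. Since $N$ is free over $\ex W_j$, the cohomology of the latter is $(\ex^{\mathrm{top}}W_j)\cdot N$, which vanishes in any given weight for large $j$.

So the second page on the fibre is concentrated in the weights $a$ and $b$. One application of $\tau$ therefore moves every class into the filtration step of highest weight, and a second one annihilates it. Thus $\tau^2$ vanishes on the fibre and raises the Leray--Serre filtration over the $n$-dimensional base $M$. This proves~\eqref{eq:ghost}.

By (F1), equation~\eqref{eq:ghost} holds for all free $F$ and for filtered colimits of free modules. Let $D$ be the graded dual of $\ex I$, so that $D_{-j}=\Hom(\ex^jI,\Q)$ and $I$ acts by contraction. For every finite-dimensional $I_0\subset I$ the module $D$ is free over $\ex I_0$. Hence
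\[
D=\varinjlim_{I_0}\,\ex I\otimes_{\bigwedge I_0}D
\]
is a filtered colimit of free modules. Moreover $\Gamma$ acts on $D$, and $\Ind D\cong D\otimes\Q\Gamma$.

Put $t=2(n+1)^2$. Filtering $C$ by its skeleta we conclude that $\tau^t=0$ on $H_{a,b}(D\otimes C)$. By~\eqref{eq:eps} the same holds on $H_{a,b}(D)$. But $H_{0,t}(D)=H^*(Y;\Q)$, and $\tau^t(1)$ is the class of the constant $1\in D_0$ in $H_{-t,0}(D)$. This class is non-zero, as one sees by restriction to a point, where the form $\theta$ vanishes. This contradiction finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contr}\,{\rm(b)}]
After passing to a finite covering we may assume that $\Gamma$ has no proper subgroup of finite index. Then $\Gamma$ acts trivially on every finitely generated abelian group. By Malcev's theorem it also acts trivially on every finite-dimensional rational vector space.

Suppose that $H_i(X;\Z)$ is finitely generated for $i<r$. We show the same for $W=H_r(X;\Z)$.

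Call a complex of $\Z\Gamma$-modules \emph{$s$-finite} if it is quasi-isomorphic to a bounded below free complex which is finitely generated in degrees $\le s$. If the trivial module $\Z$ is $s$-finite, then so is every finitely generated abelian group with trivial action. In that case the kernel of the augmentation $C_*(X)\to\Z$ is $\min(s+2,r-1)$-finite, because its homology starts in degree $2$. Hence $\Z$ is $\min(s+3,r)$-finite. By induction $\Z$ is $r$-finite.

The groups $H_i(\Lambda X;\Z)$ with $i<r-1$ are finitely generated ab\-el\-ian, so the truncation $\tau_{<r-1}C_*(\Lambda X)$ is $r$-finite. By (F2), $\tau_{\ge r-1}C_*(\Lambda X)$ is $(r-1)$-finite. Hence $H_{r-1}(\Lambda X;\Z)$ is a finitely generated $\Z\Gamma$-module. The equivariant map $H_{r-1}(\Lambda X;\Z)\to W$ given by evaluation extends the suspension $H_{r-1}(G;\Z)\to W$, so its cokernel is a finitely generated abelian group. Therefore $W$ is finitely generated over $\Z\Gamma$.

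Let $T$ be the torsion subgroup of $W$. By part (a), $W\otimes\Q$ is finite-dimensional, so $\Gamma$ acts trivially on $W/T$. Thus $W/T$ is a free abelian group of finite rank, and it is finitely presented over $\Z\Gamma$. Hence $T$ is finitely generated over $\Z\Gamma$ and has bounded exponent. By part (a), $T/pT$ is finite for every prime $p$. So $T$ is finite.
\end{proof}

\section{The homology of the based loop space}\label{sec:hopf}

In this section we prove Theorem~\ref{thm:contr}\,(c). So $X$ has the homotopy type of a finite simply-connected complex. We fix a prime $p$ and use coefficients in $k=\F_p$. Let $\mathcal A$ be the Steenrod algebra and let $H=H_*(G)$ be the Pontryagin algebra.

By Adams and Hilton~\cite{AH}, $H$ is the homology of a finitely generated free differential graded algebra, and self-maps of $X$ act through endomorphisms of this algebra. Over $\F_p$ there are only finitely many such endomorphisms. After passing to a finite covering we may therefore assume that $\Gamma$ acts trivially on $H$ and that $M$ is oriented. We also see that $\dim H_d$ grows at most exponentially.

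The first lemma is an application of the results of Moore and Smith on multiplicative fibrations~\cite{MS,Sm}. We include the argument.

\begin{lemma}\label{lem:kill}
For $d\ge1$ let $J_d\subset H^*(G)$ be the ideal generated by $\mathcal A\cdot\widetilde H^{<d}(G)$. There are a connected H-space $G_d$ of finite type and an H-map $f_d:G_d\to G$ with $\ker f_d^*=J_d$.
\end{lemma}

\begin{proof}
We use repeatedly that a connected commutative Hopf algebra is free over a Hopf subalgebra~\cite[4.4]{MM}. This does not require coassociativity.

Put $G_1=G$ and assume that $G_d$ is constructed. The Hopf subalgebra $H^*(G)/J_d$ of $H^*(G_d)$ vanishes in positive degrees below $d$, so its elements of degree $d$ are primitive. A basis of them defines an H-map $g:G_d\to K=K(\Z/p,d)^r$. Let $G_{d+1}$ be its homotopy fibre and let $R$ be the image of $g^*$. It suffices to show that
\begin{equation}\label{eq:kernel}
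\ker\big(H^*(G_d)\to H^*(G_{d+1})\big)=R^+\cdot H^*(G_d).
\end{equation}
Indeed, by freeness this ideal meets $H^*(G)/J_d$ in $J_{d+1}/J_d$.

Let $S\subset H^*(K)$ be the Hopf kernel of $g^*$. It is a primitively generated free graded commutative algebra, polynomial if $p=2$. The Eilenberg--Moore spectral sequence of $G_{d+1}\to G_d\to K$ converges (for $d=1$ see~\cite{Dw}). By change of rings
\[
E_2=\big(H^*(G_d)/R^+H^*(G_d)\big)\otimes\Tor^S(k,k),
\]
and the first factor is the column $0$. We have to show that no differential hits this column.

For $p=2$ the second factor is an exterior algebra generated in column $-1$, so the spectral sequence collapses. For odd $p$ it is the product of an exterior algebra on classes $\sigma y$, for the even generators $y$ of $S$, and a divided power algebra on classes $\sigma z$, for the odd primitive generators $z$. Let $z$ have degree $2m+1$. Since $g^*z=0$, the spectral sequence of the path fibration of $K(\Z/p,2m+1)$ maps to ours. The known differentials of the former give $d_s\gamma_j(\sigma z)=0$ for $s<p-1$ and, up to a unit,
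\[
d_{p-1}\gamma_j(\sigma z)=\sigma(\beta P^mz)\,\gamma_{j-p}(\sigma z).
\]
By Cartan's description of $H^*(K)$, the classes $\beta P^mz$ are linearly independent modulo decomposables in $H^*(K)$, hence also in $S$. Therefore $d_{p-1}$ does not hit the column $0$, and $E_p$ is generated by the columns $0$ and $-1$. So all later differentials vanish. This proves~\eqref{eq:kernel}.
\end{proof}

\begin{proposition}\label{pro:count}
The numbers $r(d)=\dim (H^*(G)/J_d)^d$ grow at most linearly in $d$.
\end{proposition}

\begin{proof}
Write $R\pi_*k=k\oplus\mathcal E$, using the section of point curves, and let $U=\tau_{<d}\,\mathcal E$. The cohomology sheaves of $U$ are constant of total rank $\ell=\dim\widetilde H^{<d}(G)$. Represent the adjoint morphism $\pi^*U\to k$ by a map $\mathcal U\to k$ of bounded complexes of sheaves on $Y$. Let $\mathcal K=k\oplus\mathcal U[1]$ be its cone.

The composition $U\to\mathcal E\to R\pi_*\mathcal K$ vanishes, so $\mathcal E\to R\pi_*\mathcal K$ factors through $\tau_{\ge d}\,\mathcal E$. As $\Gamma$ acts trivially, $H^d(M;\tau_{\ge d}\,\mathcal E)=H^d(G)$. Hence every $y\in H^d(G)$ gives a class $\tilde y\in H^d(Y;\mathcal K)$ whose restriction to each fibre is the image of $y$ under $k\to\mathcal K$.

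Let $r=r(d)\ge2$ and let $y_1,\dots,y_r$ represent a basis of $(H^*(G)/J_d)^d$. Embed $M$ in some $\R^L$ and fix a small $\varepsilon>0$. For $1\le i\le r$ let $N_i\subset M$ be the open set of points having a coordinate at distance less than $\varepsilon/(3r)$ from $\varepsilon(\Z+i/r)$. Every point lies in at most $L$ of these sets. Each complement $M\setminus N_i$ is a finite disjoint union of compact sets contained in balls.

Over a ball the class $\tilde y_i$ comes from $k$. So its image in the cohomology of $\mathcal U[1]$ vanishes over $M\setminus N_i$. Consequently $\tilde y_i$ lifts to the subcomplex
\[
\mathcal K_i=k\oplus\mathcal U_{\pi^{-1}N_i}[1]\subset\mathcal K,
\]
where the subscript denotes restriction followed by extension by zero.

Put $j=\lfloor r/2\rfloor$. Let $\mathcal F\subset\mathcal K^{\otimes j}$ be the subcomplex formed by the summands with at most $L$ factors $\mathcal U[1]$. Its cohomology sheaves are locally constant of total rank at most $(1+j\ell)^L$. For $i_1<\dots<i_j$ we have $\mathcal K_{i_1}\otimes\dots\otimes\mathcal K_{i_j}\subset\mathcal F$, since more than $L$ of the sets $N_i$ have empty intersection. So the $\binom rj$ products $\tilde y_{i_1}\cdots\tilde y_{i_j}$ lift to $H^{jd}(Y;\mathcal F)$.

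These lifts are linearly independent. To see this, pull back along $G_d\to G\to Y$. There $\mathcal U$ is a sum of shifted constant sheaves, and $\mathcal U\to k$ is zero in the derived category because $f_d^*$ kills $\widetilde H^{<d}(G)$. So $k\to\mathcal K$ has a retraction over $G_d$. Its $j$-th tensor power sends our classes to the products $f_d^*y_{i_1}\cdots f_d^*y_{i_j}$. By Lemma~\ref{lem:kill} the $f_d^*y_i$ are linearly independent primitive elements of a Hopf algebra, so their squarefree products are linearly independent.

Now (F3) gives
\[
\frac{2^r}{r+1}\le\binom rj\le B(1+r\ell)^L .
\]
Since $B$ and $L$ are independent of $d$, and $\ell$ grows at most exponentially in $d$, the claim follows.
\end{proof}

We call a function of $N$ \emph{quasi-polynomial} if it is bounded by $\exp(C\log^CN)$ for some $C$ and all large $N$. Sums, products and compositions of such functions are again quasi-polynomial. Let $q(N)$ be the number of elements of degree $\le N$ in a minimal set of algebra generators of $H^*(G)$. Then
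\[
q(N)\le\dim\mathcal A^{\le N}\cdot\sum_{d\le N}r(d),\qquad \dim\mathcal A^{\le N}\le\exp(C\log^2N).
\]
So $q$ is quasi-polynomial by Proposition~\ref{pro:count}. The next step is a variant of~\cite[Section 7]{DX}.

\begin{proposition}\label{pro:poly}
The sums $\sum_{i\le N}\dim H_i$ grow at most polynomially.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $A_N$ be the quotient Hopf algebra of $H$ dual to the subalgebra of $H^*(G)$ generated in degrees $\le N$. A class $y$ of degree $i$ lies in the $i$-th step of the Eilenberg--Moore filtration of $H^*(\Omega X)$. This step is stable under $\mathcal A$, cf.~\cite{Sm}, and is concentrated in degrees $\le ni$. Hence $y^{p^a}=0$ for $p^a>n$. So $A_N$ is finite-dimensional, and its top degree $\tau(N)\le pnNq(N)$ is quasi-polynomial.

By the depth theorem of F\'elix, Halperin, Lemaire and Thomas~\cite{FHLT} there is a non-zero homogeneous class $\phi\in\Ext^s_H(k,H)$ for some $s$. We grade $\Ext$ so that right multiplication by $H_i$ raises degrees by $i$. The group $\Ext^s_H(k,H)$ is the graded dual of $\Tor_s^H(H^*(G),k)$, so it is the inverse limit of the groups $\Ext^s_H(k,A_N)$. Thus $\phi$ has non-zero image in $\Ext^s_H(k,A_{N_0})$ for some $N_0$.

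\smallskip
\emph{Step 2.} Let $R(N)$ be the total dimension of $\Ext_H^{\le s}(k,A_N)$ in degrees $\ge\deg\phi$. We show that $R$ is quasi-polynomial.

Let $K$ be the Hopf kernel of $H\to A_N$. Since $A_N$ is a Frobenius algebra, it is a shift of the coinduced module $\Hom_K(H,k)$. So $R(N)$ is the dimension of $\Tor^K_{\le s}(k,k)$ in internal degrees $\le D=\tau(N)-\deg\phi$.

Filter $K$ by the powers of its augmentation ideal, and filter the resulting restricted enveloping algebra by word length. We obtain a tensor product of exterior algebras and of polynomial algebras truncated at height $p$, each on one generator. Passing to associated graded algebras does not decrease $\Tor$. Hence $\Tor_i^K(k,k)$ has dimension at most $(1+\nu)^i$ in degrees $\le D$, where $\nu$ is the number of factors generated in degrees $\le D$. This number is determined by the Poincar\'e series of $K$. Borel's structure theorem, applied to the quotient of $H^*(G)$ dual to $K$, gives $\nu\le q(D)(1+\log_2D)$. This proves the claim.

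\smallskip
\emph{Step 3.} We show that there is a constant $C$ with
\begin{equation}\label{eq:dyadic}
q(N)-q(N/2)\le C\log(2+R(N))\qquad\text{for }N\ge2N_0 .
\end{equation}
The primitive elements of $A_N$ have degree $\le N$. Those of degree $>N/2$ span a space of dimension $q(N)-q(N/2)$. Their brackets and $p$-th powers vanish, and they map to zero in $A_{N_0}$. If~\eqref{eq:dyadic} fails for a sufficiently large $C$, then disjoint subsets of a basis of this space generate Hopf subalgebras $E_1,\dots,E_{s+1}$ of $A_N$ with
\begin{equation}\label{eq:sizes}
\dim E_{i+1}>(\dim E_1\cdots\dim E_i)^{s+1}R(N),\qquad 0\le i\le s .
\end{equation}
The algebra $A_N$ is free over $E=E_1\otimes\dots\otimes E_{s+1}$. For an $E$-module $V$ put $T^j(V)=\Ext_H^j(k,A_N\otimes_EV)$. Let $t_i$ span the socle of $E_i$ and put
\[
V_i=E_1/t_1\otimes\dots\otimes E_i/t_i,\qquad F_i=E_{i+1}\otimes\dots\otimes E_{s+1}.
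\]
We construct classes $\phi_i\in T^{s-i}(V_i\otimes F_i)$ of degree $\ge\deg\phi$ whose images in $T^{s-i}(V_i)$ are non-zero. For $i=s+1$ this is a contradiction.

Let $\phi_0$ be the image of $\phi$. It has the required property, since $A_N\to A_{N_0}$ factors through $A_N\otimes_Ek$.

Assume that $\phi_i$ is given, and let $E'=E_1\otimes\dots\otimes E_i$. Iterating the embedding $V\to\Hom_k(E',V)$ gives a coresolution of $V_i\otimes F_i$ by free $E$-modules. Its $j$-th term has rank at most $(\dim E')^{j+1}$ and is generated in degrees $\le0$. So $T^{s-i}(V_i\otimes F_i)$ has dimension at most $(\dim E')^{s+1}R(N)$ in degrees $\ge\deg\phi$. By~\eqref{eq:sizes} the $E_{i+1}$-module generated by $\phi_i$ is not free. Therefore $t_{i+1}$ annihilates $\phi_i$.

Multiplication by $t_{i+1}$ is the projection $V_i\otimes F_i\to V_i\otimes F_{i+1}$ followed by the injection in the exact sequence
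\[
0\to V_i\otimes F_{i+1}\to V_i\otimes F_i\to V_{i+1}\otimes F_{i+1}\to0 .
\]
Hence the image of $\phi_i$ in $T^{s-i}(V_i\otimes F_{i+1})$ is the coboundary of a class $\phi_{i+1}$ of degree $\deg\phi_i+\deg t_{i+1}$. The augmentation of $F_{i+1}$ maps this exact sequence to $0\to V_i\to V_i\otimes E_{i+1}\to V_{i+1}\to0$. So the image of $\phi_{i+1}$ in $T^{s-i-1}(V_{i+1})$ has non-zero coboundary. This completes the induction and proves~\eqref{eq:dyadic}.

\smallskip
\emph{Step 4.} Summing~\eqref{eq:dyadic} over dyadic intervals shows that $q(N)$ is bounded by a power of $\log N$. Hence $\sum_{i\le N}\dim H_i\le(N+1)^{q(N)}$ is quasi-polynomial. For a finite simply-connected complex these sums either grow at most polynomially, or are eventually at least $c^{\sqrt N}$ for some $c>1$, cf.~\cite[Thm.~A]{FHT2}. So the growth is polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contr}\,{\rm(c)}]
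The Hopf algebra $H$ has finite depth and polynomial growth. By~\cite{FHT1} it is a finitely generated module over a central polynomial subalgebra $k[z_1,\dots,z_\ell]$.

We now argue as Jones and McCleary~\cite{JM}. Consider the Serre spectral sequence of $Y\to M$, regraded by Poincar\'e duality:
\[
E^2=H^{-*}(M)\otimes H\ \Longrightarrow\ H_{*+n}(Y).
\]
It is a spectral sequence of algebras for the Chas--Sullivan product. This is due to Cohen, Jones and Yan~\cite{CJY}; for manifolds which are not simply-connected see~\cite{Me}. If a power $z$ of some $z_i$ survives to $E^r$, then it is central there, and $d^r(z^p)=pz^{p-1}d^rz=0$. As $d^r=0$ for $r>n$, the polynomial algebra on $z_1^{p^n},\dots,z_\ell^{p^n}$ consists of permanent cycles. It lies in the column $H^0(M)\otimes H$, which no differential hits.

By (F3) the Betti numbers of $Y$ are bounded. Hence $\ell\le1$, and the Betti numbers of $\Omega X$ are bounded too. By McCleary's theorem~\cite{Mc} this is possible only if $H^*(X;\F_p)$ is generated by at most one element.

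This holds for every prime $p$. A generator has degree at least $2$, so $H^*(X;\F_p)$ is never non-zero in two consecutive degrees. Therefore $H^*(X;\Z)$ is torsion-free, and it is either trivial or of the form $\Z[x]/(x^{h+1})$ with $h\ge1$. In the first case $X$ is contractible. In the second case, by the theorems of Adams and Toda (cf.~\cite[4.L]{Ha}), this is the cohomology ring of a sphere, of $\mathbb CP^h$, of $\mathbb HP^h$, or of the Cayley plane.
\end{proof}

\begin{example}\rm
Let $N$ be any compact aspherical manifold, and let $Q$ be the Stiefel manifold $V_2(\R^{2l+1})$, $l\ge2$, or the Wu manifold $SU(3)/SO(3)$. The universal covering of $N\times Q$ has the rational homology of a sphere, but its integral homology contains $2$-torsion. By Theorem~\ref{thm:contr}\,(c) every Finsler metric on $N\times Q$ has infinitely many contractible closed geodesics.
\end{example}

\section{Closed geodesics on non-aspherical manifolds}\label{sec:proof}

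Theorem~\ref{thm:contr}\,(a) provides the algebraic input needed to apply the method of Bangert and Hingston~\cite{BH} to an arbitrary group.

\begin{proposition}\label{pro:conj}
If $M$ is not aspherical and has only finitely many geometrically distinct closed geodesics, then $\Gamma$ has finitely many conjugacy classes.
\end{proposition}

\begin{proof}
Let $W=\pi_m(M)=H_m(X;\Z)$, $m\ge2$, be the first non-trivial higher homotopy group. It is also the first non-trivial homology group $H_{m-1}(\Lambda X,X;\Z)$ of the pair $(\Lambda X,X)$. By (F2) it is finitely generated over $\Z\Gamma$.

We claim that $W/pW\ne0$ for some prime $p$. Otherwise $W$ is divisible, and a simple quotient module $S$ of $W$ is a rational vector space. It is finite-dimensional by Theorem~\ref{thm:contr}\,(a). But $\Gamma$ is finitely generated, so it acts on $S$ by matrices whose denominators involve only finitely many primes. Then $S$ cannot be finitely generated over $\Z\Gamma$. This proves the claim. By Theorem~\ref{thm:contr}\,(a) the group $W/pW$ is finite.

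Assume that $\Gamma$ has infinitely many conjugacy classes. Each non-trivial one contains a shortest closed curve. So there is a closed geodesic $c$ of which infinitely many iterates are shortest in their free homotopy classes. Define the stable length of $g\in\Gamma$ as $\lim_j\lambda(g^j)/j$, where $\lambda$ denotes the minimal length in a free homotopy class. Then the class $g$ of $c$ has stable length $l=L(c)$, all iterates $c^j$ are shortest in their classes, and $g$ has infinite order. Replacing $c$ by an iterate, we may assume that $g$ acts trivially on $W/pW$.

Let $\Lambda_j$ be the space of curves $\sigma:\R\to X$ with $\sigma(t+1)=g^j\sigma(t)$. It covers the component of $c^j$ in $\Lambda M$. The fibration $\Omega X\to\Lambda_j\to X$ gives an exact sequence
\[
W\xrightarrow{\ g^j-1\ }W\longrightarrow\pi_{m-1}(\Lambda_j).
\]
Fix a family of loops based at $c(0)$ and parametrized by $S^{m-1}$ which represents an element of $W\setminus pW$. Concatenation with $c^j$ gives a homotopically non-trivial sphere in $\Lambda_j$. With a suitable parametrization we have $\sqrt E\le jl+C$ on this sphere, where $C$ is independent of $j$.

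For a prime closed geodesic $c'$, the difference between the length of its $i$-th iterate and the stable length of the class of this iterate is a linear function of $i$. So it either vanishes identically or tends to infinity. There are only finitely many $c'$. Hence for large $j$ no closed geodesic freely homotopic to $c^j$ has length in $(jl,jl+C]$.

The gradient flow therefore deforms our sphere into a tubular neighbourhood of the finitely many minimal orbits. Since $g$ has infinite order, these orbits lift to lines in $\Lambda_j$. So the sphere is null-homotopic, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $M$ is not aspherical. By Proposition~\ref{pro:conj} the group $\Gamma$ has finitely many conjugacy classes. So it has finitely many normal subgroups, and hence finitely many subgroups of finite index. By Theorem~\ref{thm:contr}\,(b) and (c), $X$ has the integral cohomology ring of a symmetric space $P$ of rank one.

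Let $\Gamma$ be infinite and put $d=n-\dim P$. Since $X$ is not compact, $d\ge1$. After passing to a finite covering we may assume that $\Gamma$ has no proper subgroup of finite index. Then it acts trivially on $H^*(X;\Q)$, and there is a spectral sequence
\[
H^i(\Gamma;\Q\Gamma)\otimes H^j(X;\Q)\ \Longrightarrow\ H^{i+j}_c(X;\Q)\cong H_{n-i-j}(X;\Q).
\]
Comparing the lowest non-zero terms gives $H^d(\Gamma;\Q\Gamma)\cong\Q$. If $d=1$, then $\Gamma$ has two ends and is virtually infinite cyclic. If $d=2$, then $\Gamma$ is virtually a surface group by a theorem of Bowditch~\cite{Bo}. In both cases $\Gamma$ has proper subgroups of finite index. Hence $d\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:appl}]
(a) If both summands have non-trivial fundamental group, then $\Gamma$ is a non-trivial free product. It has infinitely many conjugacy classes and more than one end. The latter implies $H_{n-1}(X;\Z)\ne0$, so $M$ is not aspherical and Theorem~\ref{thm:main} applies. This case is also contained in~\cite{RT}.

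Now let $M_2$ be simply-connected. Then $H_j(M_2;k)\ne0$ for some field $k$ and some $2\le j\le n-2$. The covering $X$ is the connected sum of the universal covering of $M_1$ with infinitely many copies of $M_2$. So $H_j(X;k)$ is infinite-dimensional. By Theorem~\ref{thm:contr}\,(a) there are infinitely many contractible closed geodesics.

(b) In case (b) of Theorem~\ref{thm:main} we have $\dim P\ge2$, so $n\ge5$ if $\Gamma$ is infinite.

(c) In both cases of Theorem~\ref{thm:main} the homology of $X$ is torsion-free.

The last statement follows from the solution of the Riemannian problem for finite fundamental groups, \cite[Thm.~A]{CDZ} and \cite[Cor.~B]{W}.
\end{proof}

\section{A remark on the remaining cases}\label{sec:remark}

Combine Theorem~\ref{thm:main} with~\cite{CDZ,W}. A compact Riemannian manifold of dimension at least two with only finitely many closed geodesics would have infinite fundamental group, and would be of one of two types.
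\begin{itemize}
\item[(a)] It is aspherical, and every element of $\Gamma$ is conjugate to a power of one of finitely many elements.
\item[(b)] The group $\Gamma$ has finitely many conjugacy classes, and $X$ has the integral cohomology ring of a symmetric space $P$ of rank one with $\dim P\le n-3$.
\end{itemize}
If in case (b) the group is not virtually torsion-free, then $X$ is homotopy equivalent to a sphere of odd dimension. Indeed, some non-trivial element of finite order then acts freely on $X$ and trivially on its homology, so $\chi(X)=0$ by the Lefschetz theorem.

Our arguments do not exclude either type. In particular, the question of Duan and Xie~\cite{DX} whether finiteness of the number of closed geodesics forces $\Gamma$ to be finite remains open. Theorem~\ref{thm:main} shows that for non-aspherical manifolds their description of the cohomology of $X$ holds regardless of the answer.

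\begin{thebibliography}{FHLT}
\bibitem[AH]{AH} J.F. Adams and P.J. Hilton, On the chain algebra of a loop space, Comment. Math. Helv. 30 (1956) 305--330.
\bibitem[BH]{BH} V. Bangert and N. Hingston, Closed geodesics on manifolds with infinite abelian fundamental group, J. Differential Geom. 19 (1984) 277--282.
\bibitem[BK]{BK} V. Bangert and W. Klingenberg, Homology generated by iterated closed geodesics, Topology 22 (1983) 379--388.
\bibitem[BL]{BL} V. Bangert and Y. Long, The existence of two closed geodesics on every Finsler 2-sphere, Math. Ann. 346 (2010) 335--366.
\bibitem[Bo]{Bo} B.H. Bowditch, Planar groups and the Seifert conjecture, J. Reine Angew. Math. 576 (2004) 11--62.
\bibitem[CDZ]{CDZ} Z. Chen, S. Deng and H. Zhang, Infinitely many closed geodesics on manifolds with finite fundamental group, arXiv:2612.19995.
\bibitem[CJY]{CJY} R.L. Cohen, J.D.S. Jones and J. Yan, The loop homology algebra of spheres and projective spaces, Progr. Math. 215 (2004) 77--92.
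\bibitem[CM]{CM} G. Contreras and M. Mazzucchelli, Closed geodesics and the first Betti number, arXiv:2407.02995.
\bibitem[DX]{DX} H. Duan and D. Xie, Closed geodesics and the growth of free loop homology, arXiv:2612.43137.
\bibitem[Dw]{Dw} W.G. Dwyer, Strong convergence of the Eilenberg--Moore spectral sequence, Topology 13 (1974) 255--265.
\bibitem[FHLT]{FHLT} Y. F\'elix, S. Halperin, J.-M. Lemaire and J.-C. Thomas, Mod $p$ loop space homology, Invent. Math. 95 (1989) 247--262.
\bibitem[FHT1]{FHT1} Y. F\'elix, S. Halperin and J.-C. Thomas, Elliptic Hopf algebras, J. London Math. Soc. 43 (1991) 545--555.
\bibitem[FHT2]{FHT2} Y. F\'elix, S. Halperin and J.-C. Thomas, Elliptic spaces II, Enseign. Math. 39 (1993) 25--32.
\bibitem[GM]{GM} D. Gromoll and W. Meyer, Periodic geodesics on compact Riemannian manifolds, J. Differential Geom. 3 (1969) 493--510.
\bibitem[Ha]{Ha} A. Hatcher, Algebraic Topology, Cambridge Univ. Press, 2002.
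\bibitem[JM]{JM} J.D.S. Jones and J. McCleary, String homology, and closed geodesics on manifolds which are elliptic spaces, Algebr. Geom. Topol. 16 (2016) 2677--2690.
\bibitem[Kr]{Kr} P.H. Kropholler, On groups of type $(FP)_\infty$, J. Pure Appl. Algebra 90 (1993) 55--67.
\bibitem[Lu]{Lu} G. Lu, Splitting lemmas for the Finsler energy functional on the space of $H^1$-curves, Proc. London Math. Soc. 113 (2016) 24--76.
\bibitem[Mc]{Mc} J. McCleary, On the mod $p$ Betti numbers of loop spaces, Invent. Math. 87 (1987) 643--654.
\bibitem[Me]{Me} L. Meier, Spectral sequences in string topology, Algebr. Geom. Topol. 11 (2011) 2829--2860.
\bibitem[MM]{MM} J.W. Milnor and J.C. Moore, On the structure of Hopf algebras, Ann. of Math. 81 (1965) 211--264.
\bibitem[MS]{MS} J.C. Moore and L. Smith, Hopf algebras and multiplicative fibrations I, II, Amer. J. Math. 90 (1968) 752--780, 1113--1150.
\bibitem[OAI]{OAI} OpenAI, Infinitely many closed geodesic images on every Riemannian sphere, preprint (2026), github.com/openai/math.
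\bibitem[Ra]{Ra} H.-B. Rademacher, Morse-Theorie und geschlossene Geod\"atische, Bonner Math. Schriften 229 (1992).
\bibitem[RT]{RT} H.-B. Rademacher and I.A. Taimanov, Closed geodesics on connected sums and 3-manifolds, arXiv:1809.04588.
\bibitem[SZ]{SZ} E. Shelukhin and J. Zhang, Remark on non-contractible closed geodesics and homotopy groups, arXiv:2307.13877.
\bibitem[Sm]{Sm} L. Smith, Lectures on the Eilenberg--Moore Spectral Sequence, Lecture Notes in Math. 134, Springer, 1970.
\bibitem[T]{T} I.A. Taimanov, Closed geodesics on non-simply-connected manifolds, Siberian Math. J. 34 (1993) 1154--1160.
\bibitem[VS]{VS} M. Vigu\'e-Poirrier and D. Sullivan, The homology theory of the closed geodesic problem, J. Differential Geom. 11 (1976) 633--644.
\bibitem[W]{W} Y. Wang, A solution to the closed geodesic problem for simply connected manifolds, arXiv:2612.26942.
\end{thebibliography}
\end{document}
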